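# The Gaussian log-Sobolev deficit: a structure theorem and dimension independence of the sharp stability constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sharp $L^2$ stability constant of the Gaussian logarithmic Sobolev inequality is the same in all dimensions $N\ge2$, and we determine it within a factor $2.3$. We also characterize the deficit, up to universal constants, as the least cost of writing a measure as a mixture of almost Gaussian pieces. This answers a question of Eldan, Lehec and Shenfeld, together with its stronger versions for relative entropy and Fisher information. Dimension-free stability of Nelson's hypercontractive inequality follows.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^N$ and $\gamma_b$ its translate by $b$. Thus $\gamma_b=e_b^2\gamma$, where $e_b(x)=\exp(b\cdot x/2-|b|^2/4)$. Unmarked integrals, norms and inner products refer to $\gamma$. For real $v\in H^1=H^1(\gamma)$, Gross's inequality states that
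$$\delta(v):=2\int|\nabla v|^2-\operatorname{Ent}(v^2)\ge0,\qquad \operatorname{Ent}(v^2)=\int v^2\log\frac{v^2}{\|v\|^2}.$$
Equality holds exactly for the multiples of the functions $e_b$ (Carlen). The squared $L^2$ distance to this family is
$$d(v)^2=\|v\|^2-m(v),\qquad m(v)=\sup_b\langle v,e_b\rangle^2 .$$
The *sharp stability constant* is
$$\kappa_N=\inf\{\delta(v)/d(v)^2:\ v\in H^1,\ d(v)>0\}.$$

For a probability measure $\mu=v^2\gamma$ with $v\ge0$ we write
$$\delta(\mu)=\delta(v)=\tfrac12I(\mu|\gamma)-H(\mu|\gamma),$$
where $I$ is the relative Fisher information and $H$ the relative entropy. This expression is unchanged if $\gamma$ is replaced by $\gamma_b$. We write $S(p)=-\sum p_i\log p_i$ for Shannon entropy, and $h(s)=S(s,1-s)$.

### Previous results

Dolbeault, Esteban, Figalli, Frank and Loss [1] proved that $\kappa_N\ge\beta/2$, where $\beta>0$ is a small constructive constant coming from their stability theorem for the Sobolev inequality. Dovetta and Serra [2], whose constant is $Q=\pi\kappa_N$, proved that $\kappa_N<2\log2$ and that $\kappa_N$ is attained. They describe the determination of this constant as a major open problem, and note that it is open whether it depends on $N$.

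Eldan, Lehec and Shenfeld [3] showed that the deficit does not control the Wasserstein distance to a single Gaussian. The reason is that $\delta(p*\gamma)\le S(p)$ for every discrete $p$. They proved that $W_2^3(\mu,\nu*\gamma)\le15\sqrt N\,\delta(\mu)$ for some measure $\nu$. They asked [3, Question 7] whether there is always a discrete $p$ with
$$S(p)\le C\delta(\mu),\qquad W_2^2(\mu,p*\gamma)\le C\delta(\mu),$$
where $C$ is universal. They also asked whether $W_2^2$ can be replaced by relative entropy or Fisher information. Strong dimension-free estimates were known under extra hypotheses, notably a Poincaré inequality (Fathi, Indrei and Ledoux [4]).

### New results

**Theorem A (the sharp constant).** *For every $N\geq 2$,*
$$\tfrac12\le\kappa_N=\kappa_2\le\kappa_1<1.15 .$$
*After a rotation, every optimizer for $\kappa_N$ has the form $v_0(x_1,x_2)\,e_b(x_3,\dots,x_N)$.*

We do not find the exact value of the constant, and we do not decide whether $\kappa_1=\kappa_2$.

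**Theorem B (structure of the deficit).** *Let $I(\mu|\gamma)<\infty$ and $0<\varepsilon\le\frac12$. There is a finite or countable decomposition $\mu=\sum p_i\mu_i$ into probability measures, with barycenters $b_i$, such that*
$$(1-\varepsilon)S(p)+\frac{\varepsilon^2}{100}\sum_ip_iI(\mu_i|\gamma_{b_i})\ \le\ \delta(\mu)\ \le\ S(p)+\frac12\sum_ip_iI(\mu_i|\gamma_{b_i}).$$
*The upper bound holds for every decomposition and every choice of the $b_i$.*

**Corollary C (the Eldan–Lehec–Shenfeld question).** *Under the same assumptions there are discrete probability measures $p,q$ on $\mathbb R^N$, each of Shannon entropy at most $\delta(\mu)/(1-\varepsilon)$, such that*
$$W_2^2(\mu,p*\gamma)\le\frac{100}{\varepsilon^2}\delta(\mu),\qquad H(\mu|p*\gamma)\le\frac{50}{\varepsilon^2}\delta(\mu),\qquad I(\mu|q*\gamma)\le\frac{1000}{\varepsilon^2}\delta(\mu).$$

The next estimates remain informative when the deficit is large.

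**Theorem D.** *Let $\mu=v^2\gamma$ be a probability measure with $0\le v\in H^1$. For every $\theta\in(0,1)$,*
$$\sup_b\int v^{2\theta}e_b^{2(1-\theta)}\ge e^{-\delta(\mu)}. \tag{1}$$
*Moreover,*
$$\delta(v)\ge\tfrac9{16}\log\frac1{m(v)}. \tag{2}$$

The measures $\frac12(\gamma_a+\gamma_{-a})$ have deficit at most $\log 2$. As $|a|\to\infty$, the left side of (1) tends to $2^{-\theta}$, and a bounded $W_2$ distance to $p*\gamma$ forces $S(p)\ge\log2-o(1)$. So the coefficient $1$ of $\delta$ in (1) is the best one valid for all $\theta$. The limiting coefficient $1$ in the entropy bound of Corollary C is also optimal.

Let $P_t$ be the Ornstein–Uhlenbeck semigroup, with generator $L=\Delta-x\cdot\nabla$.

**Corollary E (hypercontractivity).** *Let $1<p<q<\infty$ and $e^{2t}=\frac{q-1}{p-1}$. There is $c_{p,q}>0$, independent of $N$, such that every real $f$ with $\|f\|_p=1$ satisfies*
$$1-\|P_tf\|_q\ge c_{p,q}\inf_{a,b}\|f-ae^{b\cdot x}\|_p^{\max(2,p)}.$$

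Earlier deficit estimates for hypercontractivity, for restricted classes of functions, are in [5].

### Method

Theorems B and D come from minimizing a penalized deficit. Minimality forces a Poincaré inequality, and then [4] applies. This is in the spirit of the selection principle of Cicalese and Leonardi, the entropic minimization of Gowers, Green, Manners and Tao, and expander decompositions of graphs.

For Theorem A, we show that an optimizer and its derivatives are low-energy states of one Schrödinger operator. We then show that the space of such states has dimension at most three.

## 2. Preliminaries

We say that $\nu$ satisfies $\mathrm P(\lambda)$ if $\lambda\operatorname{Var}_\nu g\le\int|\nabla g|^2d\nu$ for all bounded Lipschitz $g$. By [4, Theorem 1], such a measure, with barycenter $b$ and finite Fisher information, satisfies
$$H(\nu|\gamma_b)\le\frac{c(\lambda)}2I(\nu|\gamma_b),\qquad c(\lambda)=\frac{1-\lambda+\lambda\log\lambda}{(1-\lambda)^2}=\int_0^1\frac{y\,dy}{\lambda+(1-\lambda)y}.$$
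For $0<\lambda<1$, Jensen's inequality gives $c(\lambda)\le1/(1+\lambda)$. Hence
$$\delta(\nu)\ge\Big(\frac1{c(\lambda)}-1\Big)H(\nu|\gamma_b)\ge\lambda H(\nu|\gamma_b),\qquad \delta(\nu)\ge\frac{\lambda}{2(1+\lambda)}I(\nu|\gamma_b). \tag{3}$$

The embedding $H^1\subset L^2(\gamma)$ is compact. If $\|v\|=1$ and $u=v\,(d\gamma/dx)^{1/2}$, then
$$\delta(v)=2\int|\nabla u|^2dx-\int u^2\log u^2\,dx-\frac N2\log(2\pi e^2). \tag{4}$$
A bound on $v$ in $H^1$ bounds $\nabla u$ and $(1+|x|)u$ in $L^2(dx)$. This gives compactness in $L^r(dx)$ for all $r$ near $2$, and so the entropy term in (4) is weakly continuous. Thus $\delta$ is weakly sequentially lower semicontinuous on $\{v\in H^1:\|v\|=1\}$.

## 3. The structure theorem

### Proof of Theorem B

Write $\mu=f\gamma=v^2\gamma$. If $f=\sum p_if_i$ with $f_i$ probability densities, then $f_i\le f/p_i$. Therefore
$$\sum p_iH(\mu_i|\gamma)\le H(\mu|\gamma)+S(p). \tag{5}$$
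Together with convexity of $I$, this gives $\delta(\mu)\le S(p)+\sum p_i\delta(\mu_i)$. The upper bound follows because $\delta(\mu_i)\le\frac12I(\mu_i|\gamma_{b_i})$. We now prove the lower bound.

**Step 1: an optimal decomposition exists.** Among sequences $0\le v_i\in H^1$ with $\sum v_i^2=v^2$, minimize
$$G=\sum_i\delta(v_i)+(1-\varepsilon)S(p),\qquad p_i=\|v_i\|^2.$$
The trivial decomposition has $G=\delta(\mu)$. Take a minimizing sequence with $G\le\delta(\mu)$ and with the $p_i$ in decreasing order. Then $p_i\le1/i$, so
$$\sum_{i>k}p_i\le \frac{S(p)}{\log k}\le\frac{2\delta(\mu)}{\log k}.$$
By (5),
$$2\sum_i\int|\nabla v_i|^2\le H(\mu|\gamma)+2\delta(\mu).$$

Along a diagonal subsequence, each $v_i$ therefore converges weakly in $H^1$, strongly in $L^2$, and almost everywhere. The limits satisfy $\sum v_i^2\le v^2$. The tail bound gives $\sum p_i=1$, so equality holds. All terms of $G$ are nonnegative and lower semicontinuous, so the limit is a minimizer by Fatou's lemma.

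Discard the zero pieces and put $\mu_i=v_i^2\gamma/p_i$. Then
$$\sum p_i\delta(\mu_i)+(1-\varepsilon)S(p)\le\delta(\mu). \tag{6}$$

**Step 2: each piece has a spectral gap.** Fix $\nu=\mu_i$ and a Lipschitz function $\alpha$ with values in $[0,\pi/2]$. Replace $v_i$ by the two pieces $v_i\sin\alpha$ and $v_i\cos\alpha$. With $s=\int\sin^2\alpha\,d\nu$, the sum of the deficits changes by
$$p_i\Big(2\int|\nabla\alpha|^2d\nu+\int h(\sin^2\alpha)\,d\nu-h(s)\Big),$$
and $S(p)$ increases by $p_ih(s)$. Minimality gives
$$2\int|\nabla\alpha|^2d\nu+\int h(\sin^2\alpha)\,d\nu\ge\varepsilon h(s). \tag{7}$$

We now use a truncation argument in the style of Maz'ya. Let $\psi\ge0$ be bounded and Lipschitz, with $\nu(\psi>0)\le\frac12$. For $t>0$ take
$$\alpha=\frac\pi2\min\Big\{1,\frac{(\psi^2-t)_+}{\varepsilon t}\Big\},\qquad U_t=\{t<\psi^2<(1+\varepsilon)t\}.$$
Here $s\le\frac12$, so $h(s)\ge2s\log2$. Thus (7) yields
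$$\frac{2\pi^2}{\varepsilon^2t^2}\int_{U_t}\psi^2|\nabla\psi|^2d\nu+\nu(U_t)\log2\ge2\varepsilon\log2\cdot\nu\big(\psi^2\ge(1+\varepsilon)t\big).$$
Integrating over $t\in(0,\infty)$ gives
$$\frac{2\pi^2}{\varepsilon}\int|\nabla\psi|^2d\nu\ge\frac{\varepsilon\log2}{1+\varepsilon}\int\psi^2d\nu .$$
Apply this to the positive and negative parts of $g-\operatorname{med}_\nu g$ and add. Since $3\pi^2/\log2<43$, the measure $\nu$ satisfies $\mathrm P(\varepsilon^2/43)$.

By (3), $\delta(\mu_i)\ge\frac{\varepsilon^2}{100}I(\mu_i|\gamma_{b_i})$. Inserting this in (6) completes the proof. ∎

### Proof of Corollary C

Let $p$ put mass $p_i$ at $b_i$. Merging coinciding atoms only lowers the entropy. Set
$$\bar I=\sum p_iI(\mu_i|\gamma_{b_i}),\qquad \bar H=\sum p_iH(\mu_i|\gamma_{b_i})\le\bar I/2.$$
Joint convexity and Talagrand's inequality $W_2^2(\cdot,\gamma_b)\le2H(\cdot|\gamma_b)$ give $W_2^2(\mu,p*\gamma)\le2\bar H$ and $H(\mu|p*\gamma)\le\bar H$. This proves the first two bounds.

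For the third, let $q$ put mass $q_i=p_i^2/\sum_jp_j^2$ at $b_i$. By Gibbs' inequality and Chebyshev's sum inequality,
$$S(q)\le-\sum q_i\log p_i\le-\sum p_i\log p_i.$$
Define
$$\beta_j=\frac{q_je_{b_j}^2}{\sum_kq_ke_{b_k}^2},\qquad B=\nabla\log\frac{d(q*\gamma)}{d\gamma}=\sum_j\beta_jb_j,\qquad D_i=\sum_j\beta_j|b_i-b_j|^2.$$
Then $|b_i-B|^2\le D_i$. For all $i,j$ we have
$$\beta_j\le\sqrt{\beta_j}\le \frac{p_je_{b_j}}{p_ie_{b_i}},\qquad \langle e_{b_i},e_{b_j}\rangle=e^{-|b_i-b_j|^2/8}.$$
Jensen's inequality therefore gives
$$\int e^{D_i/8}d\gamma_{b_i}\le\sum_je^{|b_i-b_j|^2/8}\int\beta_j\,d\gamma_{b_i}\le\frac1{p_i}.$$
By the variational formula for entropy, $\int D_i\,d\mu_i\le8H(\mu_i|\gamma_{b_i})-8\log p_i$. Finally, Fisher information is convex in its first argument, so
$$I(\mu|q*\gamma)\le\sum_ip_i\int|\nabla\log f_i-B|^2d\mu_i\le2\bar I+16\Big(\bar H-\sum_i p_i\log p_i\Big)\le\frac{1000}{\varepsilon^2}\delta(\mu).\qquad∎$$

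## 4. Correlation with a single Gaussian

### Proof of Theorem D

Approximating $v$ by the normalized truncations $\min\{k,\max\{v,1/k\}\}$, we may assume that $\log v$ is bounded. Indeed, the deficits converge by dominated convergence, and the suprema converge by Hölder's inequality.

Minimize
$$F(\nu)=\delta(\nu)+\theta H(\nu|\mu)$$
over probability measures $\nu=w^2\gamma$ with $0\le w\in H^1$. Gross's inequality gives $F(\nu)\ge\frac\theta2I(\nu|\gamma)-C$. By Section 2 and lower semicontinuity of relative entropy, a minimizer $\nu$ exists.

Let $g$ be bounded and Lipschitz with $\int g\,d\nu=0$, and put $\nu_\pm=(1\pm tg)\nu$ for small $t$. Direct expansion gives
$$0\le\frac{F(\nu_+)+F(\nu_-)}2-F(\nu)=\frac{t^2}2\Big(\int|\nabla g|^2d\nu-(1-\theta)\int g^2d\nu\Big)+O(t^4).$$
So $\nu$ satisfies $\mathrm P(1-\theta)$. With $b$ the barycenter of $\nu$, (3) gives
$$\delta(\mu)=F(\mu)\ge F(\nu)\ge\Big(\frac1{c(1-\theta)}-1\Big)H(\nu|\gamma_b)+\theta H(\nu|\mu). \tag{8}$$
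For any $\sigma\in(0,1)$, Jensen's inequality gives
$$(1-\sigma)H(\nu|\gamma_b)+\sigma H(\nu|\mu)\ge-\log\int v^{2\sigma}e_b^{2(1-\sigma)}.$$
The first coefficient in (8) is at least $1-\theta$, so taking $\sigma=\theta$ proves (1). For $\theta=9/16$ that coefficient is $0.5755\ldots>9/16$, so taking $\sigma=\frac12$ proves (2). ∎

### Proof that $\kappa_N\ge\frac12$

Let $\|v\|=1$ and, changing sign if necessary, let $s=\|v_-\|^2\le\frac12$. Then
$$\delta(v)=\delta(v_+)+\delta(v_-)+h(s).$$
If $s\ge\frac14$, then $\delta(v)\ge h(\frac14)>\frac12\ge\frac12d(v)^2$. If $s=0$, the claim follows from (2).

Suppose $0<s<\frac14$, and put $x=d(v_+)$ and $r=s^{-1/3}$. We have $d(v)\le x+\sqrt s$ and $h(s)\ge s(3\log r+\frac34)$. By (2) and homogeneity, $\delta(v_+)\ge\frac9{16}(x^2+x^4/2)$. Hence
$$\delta(v)-\tfrac12d(v)^2\ge\tfrac1{16}x^2+\tfrac14x^4+s\big(3\log r+\tfrac14\big)-x\sqrt s .$$
If $r\ge4$, the right side is nonnegative because $x\sqrt s\le x^2/16+4s$. If $4^{1/3}\le r\le4$, use $x\sqrt s\le\frac14x^4+\frac34rs$ and $3\log r+\frac14\ge\frac34r$. The last inequality holds at both endpoints, and so throughout by concavity. ∎

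### Proof of Corollary E

For $f\ge0$ put $M_p(f)=\sup_b\int f e_b^{2/p'}\le\|f\|_p$, where $p'$ is the conjugate exponent. We first show that
$$\|P_tf\|_q\le\|f\|_p^{\eta}\,M_p(f)^{1-\eta},\qquad\eta=e^{1/q-1/p}. \tag{9}$$
By density, assume that $f$ is smooth, bounded away from $0$, and bounded together with its derivatives.

Let $r=r(s)=1+(p-1)e^{2s}$. The symmetric operator $P_s$ maps the family $\{e_b^{2/r'}\}_b$ onto $\{e_b^{2/p'}\}_b$. Hence $M_r(P_sf)=M_p(f)$. Put $y(s)=\log(\|P_sf\|_r/M_p(f))$, and let $\mu_s$ be the probability measure proportional to $(P_sf)^r\gamma$.

Gross's differentiation formula reads $\dot y=-\dot r\,r^{-2}\delta(\mu_s)$. Inequality (1) with $\theta=1/r$ says that $\delta(\mu_s)\ge y$. Thus $y(t)\le\eta\,y(0)$, which is (9).

Now let $\|f\|_p=1$ and $D=1-\|P_tf\|_q$. If $f\ge0$, then (9) gives $D\ge(1-\eta)(1-M_p(f))$. Hölder's inequality gives $\sup_b\|f+e_b^{2/p}\|_p\ge1+M_p(f)$. The claim follows because $L^p$ is uniformly convex of power type $\max(2,p)$.

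For signed $f$, assume $s=\|f_-\|_p^p\le\frac12$. Since $|P_tf|^q\le(P_tf_+)^q+(P_tf_-)^q$, Nelson's inequality gives $\|P_tf\|_q^q\le(1-s)^{q/p-1}$. Hence $s\le C_{p,q}D$. It remains to apply the nonnegative case to $|f|$, whose deficit is at most $D$. ∎

## 5. Dimension independence

Both $\delta$ and $d$ are unchanged when a function is multiplied by a factor $e_b$ in new variables. Hence $\kappa_{N+1}\le\kappa_N$. Theorem A will follow from three lemmas.

### 5.1. An upper bound

**Lemma 1.** $\kappa_1<1.15$.

*Proof.* Let $Z=(1+e^2)/2$ and $\mu_1=Z^{-1}\cosh^2x\cdot\gamma$. Then $\frac12I(\mu_1|\gamma)=2\tanh1$. The Fisher information of $\mu_1$ with respect to Lebesgue measure is $J=2\tanh1-1$.

With $y=e^{-2|x|}$,
$$\cosh^2x\,\log\cosh^2x=(2|x|-\log4)\cosh^2x+\frac{(1+y)^2\log(1+y)}{2y}.$$
The last term equals $\frac12(1+\frac32y+\frac13y^2-\frac1{12}y^3+\cdots)$, whose tail is alternating with decreasing terms. It is therefore at least $\frac12+\frac34y+\frac18y^2$. Write $\bar\Phi$ for the Gaussian tail function, so that $e^2\bar\Phi(2)=0.16810\ldots$ and $e^8\bar\Phi(4)=0.09441\ldots$. Integration gives
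$$\int\cosh^2x\,\log\cosh^2x\ge2\sqrt{2/\pi}+2e^2-Z\log4+\tfrac12-\tfrac52e^2\bar\Phi(2)+\tfrac14e^8\bar\Phi(4)>10.662 .$$
Thus $H(\mu_1|\gamma)>10.662/Z-\log Z>1.108$.

Let $v^2\gamma$, with $v>0$, be the image of $\mu_1$ under $x\mapsto\sqrt{6/5}\,x$. By (4),
$$\delta(v)=\delta(\mu_1)-\frac J{12}+\frac12\log\frac65<0.463 .$$
A Gaussian integral gives, with $z=b\sqrt{30}/11$,
$$\langle v,e_b\rangle^2=\frac{2\sqrt{30}}{11Z}\,e^{10/11}\,e^{-11z^2/12}\cosh^2z .$$
Comparing power series shows that $\sinh^{-2}z\ge z^{-2}-\frac13$. Equivalently, $\tanh z\le z(1+\frac23z^2)^{-1/2}$ for $z>0$. Integrating, and then using the arithmetic–geometric mean inequality,
$$2\log\cosh z\le3\sqrt{1+\tfrac23z^2}-3\le\tfrac{11}{12}z^2+\tfrac1{88}.$$
Hence $m(v)\le\frac{2\sqrt{30}}{11Z}e^{81/88}<0.597$, and $\kappa_1<0.463/0.403<1.15$. ∎

### 5.2. Derivatives of an optimizer have low energy

We use the following results of Dovetta and Serra, rewritten in our normalization [2, Theorems 1.1 and 1.2, Lemma 5.1 and its proof].

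The constant $\kappa=\kappa_N$ is attained in $H^1$. If $v$ is an optimizer with $\|v\|=1$, then $u=v\,(d\gamma/dx)^{1/2}$ satisfies $|u|\le Ce^{-c|x|}$, and
$$-2Lv-v\log v^2=\kappa(v-\bar g). \tag{10}$$
Here $\bar g$ lies in the $L^2$-closed convex hull of the nearest points $\langle v,e_b\rangle e_b$, where $b$ ranges over the compact set of maximizers of $\langle v,e_b\rangle^2$.

**Lemma 2.** *Let $v$ be such an optimizer and let $\phi=av+\partial_\xi v$, with $a\in\mathbb R$ and $\xi\in\mathbb R^N$. Then $\phi\in H^1$, $\phi^2\log v^2\in L^1$, and*
$$\mathcal Q(\phi):=2\int|\nabla\phi|^2-\int\phi^2\log v^2\le\kappa\|\phi\|^2 .$$

*Proof.* In Euclidean variables, (10) expresses $\Delta u$ as a linear combination of $u$, $u\log u^2$ and a function with Gaussian decay. So $\Delta u$ decays exponentially. By interior $H^2$ estimates on unit balls, $v$, $\nabla v$ and $\nabla^2v$ lie in $L^2(\gamma)$, even after multiplication by any polynomial. Also $\log(1+v^2)\le C(1+|x|^2)$.

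Let $T=a+\partial_\xi$, with adjoint $T^*=a-\partial_\xi+x\cdot\xi$. We test (10) against $T^*\phi\in L^2$. The commutation rule $TL=LT-\partial_\xi$, extended from polynomials to the domain of $L$, gives
$$-\langle Lv,T^*\phi\rangle=\int|\nabla\phi|^2+\langle\partial_\xi v,\phi\rangle .$$
For $\epsilon>0$,
$$\langle v\log(v^2+\epsilon),T^*\phi\rangle=\int\phi^2\log(v^2+\epsilon)+2\int\frac{v^2}{v^2+\epsilon}\,\phi\,\partial_\xi v .$$
As $\epsilon\to0$, $v\log(v^2+\epsilon)\to v\log v^2$ uniformly. Moreover $\nabla v=0$ almost everywhere on $\{v=0\}$. Monotone and dominated convergence show that $\phi^2\log v^2\in L^1$ and
$$\langle v\log v^2,T^*\phi\rangle=\int\phi^2\log v^2+2\langle\partial_\xi v,\phi\rangle.$$
The terms $2\langle\partial_\xi v,\phi\rangle$ cancel in (10), leaving
$$\mathcal Q(\phi)=\kappa\|\phi\|^2-\kappa\langle\bar g,T^*\phi\rangle .$$

It remains to show that $\langle g,T^*\phi\rangle\ge0$ for each nearest point $g=\langle v,e_b\rangle e_b$. Since $b$ is a critical point of $\langle v,e_b\rangle$, we have $\langle v,(x-b)e_b\rangle=0$. Hence $\langle\phi,e_b\rangle=(a+\frac12b\cdot\xi)\langle v,e_b\rangle$. Since $Te_b=(a+\frac12b\cdot\xi)e_b$, we obtain $\langle g,T^*\phi\rangle=\langle\phi,e_b\rangle^2\ge0$. ∎

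### 5.3. There are at most three low-energy states

The next lemma holds for any $v$ with $\|v\|=1$, in any dimension.

**Lemma 3.** *Let $\mathcal E\subset H^1$ be a four-dimensional space such that $\phi^2\log v^2\in L^1$ and $\mathcal Q(\phi)\le\lambda\|\phi\|^2$ for all $\phi\in\mathcal E$. Then $\lambda>1.15$.*

*Proof.* **Step 1: centering.** We use a variant of Hersch's topological argument. For a unit vector $n\in\mathcal E$, let $\phi_1,\phi_2,\phi_3$ be an $L^2$-orthonormal basis of $\mathcal E\cap n^\perp$, and put
$$R_n=\Big(\tfrac13\sum\phi_i^2\Big)^{1/2}.$$
This function does not depend on the basis. Its orthogonal projection $V(n)$ onto $\mathcal E$ is continuous and even in $n$.

Suppose that $V(n)\notin\mathbb Rn$ for all $n$. Then $V/\|V\|:S^3\to S^3$ is homotopic to the identity. But it factors through $\mathbb{RP}^3$, so its degree is even, a contradiction.

We may therefore choose $n$ so that $R=R_n$ is orthogonal to $\phi_1,\phi_2,\phi_3$. Write
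$$\Psi=(\phi_1,\phi_2,\phi_3)/\sqrt3=R\,\omega,\qquad\omega\in S^2,$$
and let $\tau$ be the law of $\omega$ under the probability measure $R^2\gamma$. Then
$$\int\omega\,d\tau=0,\qquad\int\omega\otimes\omega\,d\tau=\tfrac13\mathrm{Id}. \tag{11}$$

**Step 2: splitting $\Psi$ at no cost in energy.** On $[-1,1]$ define
$$k(c)=8\Big(\frac{(1+4c)_+}5\Big)^4,\qquad\chi=\sqrt k .$$
Substituting $y=(1+4c)/5$, one finds
$$\frac12\int_{-1}^1k\,dc=1,\qquad\frac12\int_{-1}^1(1-c^2)\chi'^2\,dc=2,\qquad\frac12\int_{-1}^1k\log k\,dc=\log8-\frac45 .$$
For $z\in S^2$ put $w_z=R\,\chi(z\cdot\omega)$. This is a Lipschitz function of $\Psi$, so it belongs to $H^1$.

Let $\mathbb E$ denote the uniform average over $z$. The first two identities and rotational symmetry give, almost everywhere,
$$\mathbb E\,w_z^2=R^2,\qquad\mathbb E|\nabla w_z|^2=|\nabla R|^2+R^2|\nabla\omega|^2=|\nabla\Psi|^2 .$$
(On $\{R=0\}$ the gradients of $w_z$ and $\Psi$ vanish almost everywhere.)

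Put $\rho(z)=\|w_z\|^2=\int k(z\cdot\omega)\,d\tau(\omega)$, so that $\mathbb E\rho=1$. Averaging Gross's inequality for $w_z$ gives
$$2\int|\nabla\Psi|^2\ge\int R^2\log R^2+\log8-\tfrac45-\mathbb E\,\rho\log\rho .$$
Since $\int R^2\log(R^2/v^2)\ge0$, we conclude that
$$\lambda\ge\tfrac13\sum_i\mathcal Q(\phi_i)\ge\log8-\tfrac45-\mathbb E\,\rho\log\rho . \tag{12}$$

**Step 3: two bounds on $\rho$.** By (11), for each $z$ the variable $c=z\cdot\omega$ has mean $0$ and second moment $\frac13$ under $\tau$. Consequently, if $F\in C^3[-1,1]$ and $F'''\ge0$, then
$$\tfrac14F(-1)+\tfrac34F(\tfrac13)\le\int F(z\cdot\omega)\,d\tau\le\tfrac14F(1)+\tfrac34F(-\tfrac13). \tag{13}$$
Indeed, $F$ lies above its quadratic Hermite interpolant at the nodes $-1,\frac13,\frac13$, and below the one at $1,-\frac13,-\frac13$. Both two-point laws have the same first two moments as $c$.

Taking $F=k$ gives
$$\rho\ge6\,(7/15)^4>0.28 . \tag{14}$$

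Next let $P_l$ denote the Legendre polynomials. Put $a_l=\frac12\int_{-1}^1kP_l\,dc$ and $A_l=(2l+1)a_l^2$. By the Funk–Hecke formula and (11),
$$\operatorname{Var}\rho=\sum_{l\ge3}A_l\iint P_l(\omega\cdot\omega')\,d\tau(\omega)\,d\tau(\omega').$$
The $j$-th moment of $(1-c)/2$ under $\frac12k\,dc$ is $(5/8)^j\big/\binom{5+j}{j}$. This gives
$$a_0=1,\quad a_1=\frac{19}{24},\quad a_2=\frac{109}{224},\quad a_3=\frac{1583}{7168},\quad a_4=\frac{16823}{258048}.$$
Parseval's identity gives $\sum_lA_l=\frac12\int_{-1}^1 k^2dc=40/9$. Hence
$$A_3=0.34140\ldots,\qquad A_4=0.03825\ldots,\qquad\sum_{l\ge5}A_l<0.0007 .$$
The function $F=A_3P_3+A_4P_4$ has $F'''=15A_3+105A_4c>0$ on $[-1,1]$. Apply (13), using $P_3(-\frac13)=\frac{11}{27}$ and $P_4(-\frac13)=\frac1{81}$, and bound the remaining terms using $|P_l|\le1$. We get
$$\operatorname{Var}\rho\le\tfrac59A_3+\tfrac7{27}A_4+0.0007<0.201 . \tag{15}$$

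**Step 4: the entropy of $\rho$.** Let $Y$ equal $0.28$ with probability $0.28$, and $1.28$ with probability $0.72$. Then $Y$ has mean $1$ and variance $0.2016$.

Let $\Pi$ be the quadratic Hermite interpolant of $x\log x$ at the nodes $0.28,\,1.28,\,1.28$. It is convex because $x\log x$ is convex. It dominates $x\log x$ on $[0.28,\infty)$ because $(x\log x)'''<0$. By (14) and (15),
$$\mathbb E\,\rho\log\rho\le\mathbb E\,\Pi(\rho)\le\mathbb E\,\Pi(Y)=0.0784\log0.28+0.9216\log1.28<0.1278 .$$
Since $\log8-\frac45>1.2794$, inequality (12) gives $\lambda>1.1516$. ∎

### 5.4. Proof of Theorem A

The bounds $\frac12\le\kappa_N\le\kappa_2\le\kappa_1<1.15$ have already been proved. Let $N\ge3$ and let $v$ be a normalized optimizer. By Lemmas 2 and 3,
$$\dim\operatorname{span}\{v,\partial_1v,\dots,\partial_Nv\}\le3 .$$
The kernel of the map $(a,\xi)\mapsto av+\partial_\xi v$ therefore has dimension at least $N-2$. Since $v\neq0$, this kernel projects injectively onto its $\xi$ component.

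After a rotation, it follows that $\partial_jv=c_jv$ for $j=3,\dots,N$, with constants $c_j$. Thus
$$v=v_0(x_1,x_2)\,e_b(x_3,\dots,x_N)$$
for some $v_0$ and $b$. Consequently
$$\kappa_N=\frac{\delta(v)}{d(v)^2}=\frac{\delta(v_0)}{d(v_0)^2}\ge\kappa_2 .\qquad∎$$
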